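\documentclass{article}

\usepackage{amsmath,amssymb,amsthm,fullpage}
\usepackage{thm-restate}
\usepackage[colorlinks,citecolor=blue,linkcolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{observation}[theorem]{Observation}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\eps}{\varepsilon}
\newcommand{\E}{\mathbb{E}}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\slack}{slack}

\title{Linear-Size Distance Preservers for $n^{1/2-\eps}$ Pairs\\ in Directed Graphs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
A \emph{distance preserver} for $p$ demand pairs in an $n$-vertex graph is a subgraph in which every demand pair keeps its exact distance. In undirected graphs and DAGs, $O(n)$ edges suffice for $p=O(n^{1/2})$, and this range is best possible. In general directed graphs, linear size was known only for $p=O(n^{1/3})$, and Bodwin (SODA 2017) asked where the threshold lies.

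We show that its exponent is $1/2$. For every fixed $\eps>0$, every directed graph with arbitrary positive weights has a distance preserver with $O(n+p^{2+\eps})$ edges. For polynomially bounded integer weights we also determine the worst-case size for \emph{every} $p$, up to a factor $n^{\eps}$: there is a preserver with $O(n+n^{2/3+\eps}p^{2/3})$ edges, while $\Omega(n+n^{2/3}p^{2/3})$ edges are known to be necessary. At $p=n$ this lowers the exponent from $3/2$ to $4/3+\eps$, which is new even for unweighted directed graphs.

The proofs adapt the idea behind the DAG covers of Assadi, Hoppenworth, and Wein, which is to dispose of directed cycles one level at a time in a hierarchy of low-diameter clusters.
\end{abstract}

\tableofcontents

\section{Introduction}

\emph{Distance preservers}, introduced by Coppersmith and Elkin~\cite{CE06}, are the basic way to sparsify a graph when selected distances must be kept exactly. They are a building block for additive spanners and distance oracles, and they are closely tied to hopsets~\cite{BV21,KP22,HXX25}. The central question is extremal: how many edges are needed to preserve $p$ distances among $n$ vertices?

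Coppersmith and Elkin proved an upper bound of $O(n+n^{1/2}p)$ for weighted undirected graphs, and the same argument works in DAGs. They also proved a lower bound of $\Omega(n+n^{2/3}p^{2/3})$ for weighted graphs, and showed that $\omega(n^{1/2})$ pairs can require $\omega(n)$ edges even without weights. In these classes, therefore, linear size is available exactly up to $p=\Theta(n^{1/2})$.

\paragraph{Directed Graphs.}
For general directed graphs the classical upper bounds are $O(np^{1/2})$~\cite{CE06} and $O(n+n^{2/3}p)$~\cite{Bod21}. The second is linear only up to $p=O(n^{1/3})$. Both proofs use only \emph{consistency}, the property that two chosen shortest paths which visit two vertices in the same order agree between them. Consistency alone cannot give more~\cite{BHT23}; see also~\cite[Theorem~1.2]{HXX25}.

Two later results go beyond consistency. Hoppenworth, Xu, and Xu~\cite{HXX25} obtained $\widetilde O(n+n^{5/6}p^{2/3})$ edges for unweighted directed graphs. Very recently, Lin~\cite{Lin26} improved the weighted bounds by subpolynomial factors. Neither extends the linear range beyond $n^{1/3}$. For $p=n^{1/2}$ the best known exponent is still $7/6$, and for $p=n$ it is still $3/2$, with or without weights.

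\paragraph{DAGs.}
One would like to reduce the directed problem to the acyclic one. Assadi, Hoppenworth, and Wein~\cite{AHW25} showed that $O(\log n)$ sparse DAGs capture all distances of a directed graph up to a polylogarithmic factor. Filtser~\cite{Fil26} improved the distortion. Haeupler, Jiang, and Saranurak~\cite{HJS26} reached distortion $1+\eps$ by duplicating vertices, and deduced \emph{approximate} preservers with $(n+n^{1/2}p)\,n^{o(1)}$ edges for polynomial weights. These reductions do not apply to exact distances. Indeed, an exact DAG cover with few additional edges can require polynomially many DAGs~\cite{AHW25}. We will use the method of~\cite{AHW25} rather than its conclusion.

\paragraph{Defining the problem.}
All graphs below are directed and have positive edge weights.

\begin{definition}[Distance preserver]
Let $G$ be an $n$-vertex graph and let $P\subseteq V(G)\times V(G)$ be a set of $p$ \emph{demand pairs}. A subgraph $H\subseteq G$ is a \emph{distance preserver} of $G,P$ if $\dist_H(s,t)=\dist_G(s,t)$ for all $(s,t)\in P$.
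\end{definition}

\subsubsection*{Our Results.}

Our starting point is Open Question~1 of Bodwin~\cite{Bod21}, who noted that the answer lies between $n^{1/3}$ and $n^{1/2}$ and might depend on whether weights are allowed.

\begin{center}
\emph{Question: For how many demand pairs does every directed graph have a preserver with $O(n)$ edges?}
\end{center}

We determine the exponent. It is $1/2$, with or without weights.

\begin{restatable}{theorem}{linearthm}\label{thm:linear}
Fix $\eps>0$. Any $p$ demand pairs in an $n$-vertex directed graph with arbitrary positive edge weights have a distance preserver with $O(n+p^{2+\eps})$ edges.
\end{restatable}

Thus $O(n)$ edges suffice whenever $p\le n^{1/2-\eps}$. Splitting the demands into groups of size about $n^{1/(2+\eps)}$ gives $O(n+n^{1/2+\eps}p)$ edges in general. This is a polynomial improvement for every $p=n^c$ with $1/3<c<1$. It also gives a polynomial separation between weighted directed preservers and consistent path systems (cf.\ Open Question~1 of~\cite{HXX25}).

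When the weights are not enormous, we obtain the right exponent for every $p$.

\begin{restatable}{theorem}{tightthm}\label{thm:tight}
Fix $\eps>0$. Any $p$ demand pairs in an $n$-vertex directed graph with edge weights in $\{1,\dots,W\}$ have a distance preserver with $O\bigl(n+n^{2/3+\eps}p^{2/3}\log^2(2W)\bigr)$ edges.
\end{restatable}

For polynomial $W$, Theorem~\ref{thm:tight} is optimal up to the factor $n^\eps$, because the lower bound of~\cite{CE06} can be realized with such weights.\footnote{Take the vertex set $[L]\times[n/L]$, with an edge of weight $s^2$ from $(i,y)$ to $(i+1,y+s)$ for $1\le s\le n/(2L^2)$. There are $p=\Theta(n^2/L^3)$ straight paths that start in the lower half of the first layer. They are edge-disjoint, and uniquely shortest by strict convexity. Together they have $\Theta((np)^{2/3})$ edges.} Both theorems hold for every inclusion-minimal preserver $H$, as one sees by applying them to $H$ itself. Such preservers can therefore be found by greedily deleting edges.

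\paragraph{Additional Related Work.}
For undirected unweighted graphs, Bodwin and Vassilevska Williams~\cite{BV21} conjectured the bound $O(n+(np)^{2/3})$. After progress by Chen, Chen, Tan, and Yang~\cite{CCTY26}, Green-Maimon and Parter~\cite{GP26} proved it up to a factor $(\log n)^{2/3}$. Theirs is the closest work to Theorem~\ref{thm:tight}, and Section~\ref{sec:crossings} follows their plan of counting exceptional pairs of nearby edges in two ways. Low-diameter strongly connected clusters were first used for exact directed preservers in~\cite{HXX25}. The roundtrip metric is due to Cowen and Wagner~\cite{CW04}.

\section{Technical Overview}

\subsection{Arbitrary Weights}

Make shortest paths unique, and charge each edge of the preserver to one demand path by placing a \emph{mark} of that path at the head of the edge. Two paths can both have marks at two vertices only if they visit these vertices in opposite orders. In a DAG this never happens, so at most $\binom p2$ vertices carry two marks. In a general graph two paths may meet many times while traveling in opposite directions.

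The DAG cover of~\cite{AHW25} organizes a graph into nested clusters of shrinking roundtrip diameter. It treats the vertices of a cluster as interchangeable, at the price of the cluster's diameter, and it removes cycles level by level, keeping separate DAGs for the two directions of travel. We follow the same outline, with color classes of marks in the role of the DAGs. Our goal is weaker than acyclicity. We ask only that, within one color, no two paths pass near each other many times in opposite orders.

Call it a \emph{reversal} when one path goes from $x$ to $x'$ and another goes from near $x'$ to near $x$. Reversals have two useful properties. First, they survive when vertices are replaced by others from the same small cluster. One reversal therefore yields a complete bipartite family of pairs of paths with a reversal. Second, distant reversals of the same two paths are themselves visited in opposite orders. So once the upper levels have been dealt with, each pair of paths has a reversal in only a few clusters of the current level. The complete bipartite families must then have small sides, and we delete the smaller side of each.

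This deletion is affordable except at the first few levels and at levels where a cluster splits into very many parts. At those levels we use colors to separate the two directions. To prove Theorem~\ref{thm:linear}, we show that if there are more than $p^{2+\eps}$ vertices of large constant degree, then in some cluster the deletions are negligible and a constant number of colors is enough. The counting argument for DAGs then gives a contradiction.

\subsection{Integer Weights}

For Theorem~\ref{thm:tight}, we bound the deleted marks by induction, so it remains to bound one color class. Here we also use the ordering of~\cite{AHW25}: a directed low-diameter decomposition, followed by a topological sort, lines up most short pieces of the paths. We then count \emph{near-crossings}, which are pairs of path segments at which the relative position of two paths changes substantially. Every short undirected cycle of segments contains a near-crossing, so $m$ segments on $n$ vertices have $\Omega(m^3/n^2)$ of them once $m\ge 8n$. On the other hand, two paths have few near-crossings in the same order because weights are bounded, and few in opposite orders because of the coloring.

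\section{Notation}\label{sec:notation}

Hidden constants may depend on $\eps$, and we may assume that $n$ is large. We discard demands $(s,t)$ with $s=t$ or $\dist(s,t)=\infty$. Let $W$ be the largest weight. We add every missing edge with weight $nW$, which changes no shortest path of a demand. We then perturb the weights slightly, so that all shortest paths are unique and were shortest before.

For integer weights we perturb by replacing $w(e)$ with $n^5w(e)+\xi(e)$, where the $\xi(e)\in\{1,\dots,n^4\}$ are independent and uniform. By the isolation lemma~\cite{MVV87}, a given pair has a tie with probability less than $n^2/n^4$, so some choice has no ties. All distances are then integers that are at most $2n^6W$.

Let $\Pi$ be the set of shortest paths of the demands. Their union $H$ is the preserver that we analyze. For each edge $(v',v)$ of $H$, choose one path $a\in\Pi$ that contains it and create the \emph{mark} $(v,a)$. There are exactly $|E(H)|$ marks. Inside distances and other functions of vertices, a mark stands for its vertex. We write $x\prec_a y$ if $x$ strictly precedes $y$ on $a$.

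\begin{observation}\label{obs:enter}
Let $(v,a)$ and $(v,b)$ be distinct marks, and let $x\prec_a v$ and $y\prec_b v$. No vertex $s$ satisfies
$\dist(s,x)+\dist(x,v)=\dist(s,v)=\dist(s,y)+\dist(y,v)$. In particular, $x\ne y$.
\end{observation}
\begin{proof}
The unique shortest path from $s$ to $v$ would end with the edge by which $a$ enters $v$, and also with the edge by which $b$ enters $v$. These edges are different. For the last statement, take $s=x=y$.
\end{proof}

The \emph{roundtrip distance} $\rho(x,y)=\dist(x,y)+\dist(y,x)$ is a metric. Let $\phi_a(v)$ be the distance from the first vertex of $a$ to $v$, and let $f_{ab}=\phi_a-\phi_b$. The triangle inequality gives the following.

\begin{observation}\label{obs:potential}
The function $f_{ab}$ is nondecreasing along $a$ and nonincreasing along $b$, and $|f_{ab}(x)-f_{ab}(y)|\le\rho(x,y)$ for all $x,y$. If $v$ lies on the shortest path from $x$ to $y$, then $\rho(x,v),\rho(v,y)\le\rho(x,y)$.
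\end{observation}

An \emph{ultrametric} is a metric $u$ with $u(x,y)\le\max\{u(x,v),u(v,y)\}$ for all $x,y,v$. For $\delta\ge0$, the relation $u(x,y)\le\delta$ is an equivalence relation, and we call its classes \emph{$\delta$-balls}. We will often use that $u(x,y)<u(x,v)$ implies $u(y,v)=u(x,v)$.

\section{A hierarchical coloring of shortest paths}\label{sec:coloring}

This section proves Lemma~\ref{lem:color}, on which both theorems rest. We obtain our clusters from the metric Ramsey theorem of Mendel and Naor, which sharpens~\cite{BLMN05}.

\begin{lemma}[\cite{MN07}]\label{lem:ramsey}
For every $\eta\in(0,1)$ there is a positive integer $D=O(1/\eta)$ such that every $N$-point metric space $(V,\rho)$ has a subset $S$ with $|S|\ge N^{1-\eta}$ and an ultrametric $u$ on $S$ with $\rho\le u\le D\rho$.
\end{lemma}

Fix a constant $\eta\in(0,1/100]$, to be chosen in terms of $\eps$, and let
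\[
K=8D,\qquad B=\lceil K^{4/\eta}\rceil .
\]
Then $K^4\le B^\eta$ and $1/\ln B\le\eta$. Fix an integer $t^*\ge2/\eta^2$ so large that
\begin{equation}\label{eq:tail}
\sum_{t\in\mathbb Z,\ t\ge t^*/2}B^{1-2\eta t}\le\eta,
\end{equation}
and let $T=2^{B^{2t^*+2}}$. All of these constants depend only on $\eta$.

\subsection{Construction of the Hierarchy}

Let $S$ be a set of vertices with an ultrametric $u$ satisfying $\rho\le u\le D\rho$. Diameters are measured in $u$. By Observation~\ref{obs:potential}, for $x,v,y\in S$,
\begin{equation}\label{eq:between}
v\text{ lies on the shortest path from $x$ to $y$}\quad\Longrightarrow\quad u(x,v),\,u(v,y)\le D\,u(x,y).
\end{equation}

\paragraph{Blocks.}
Any $X\subseteq S$ with $|X|\ge2$ can be split into two nonempty parts so that all distances between the parts equal $\diam(X)$. This is because $u(x,y)<\diam(X)$ is an equivalence relation on $X$. Splitting recursively from $S$ gives a binary tree of sets, which we call \emph{blocks}. If a block $Z$ has parent $Z^+$, then
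\begin{equation}\label{eq:block}
u(x,y)\ge\diam(Z^+)\ge\diam(Z)\qquad\text{for all }x\in Z,\ y\in S\setminus Z.
\end{equation}
The $\delta$-balls of a block are its maximal sub-blocks of diameter at most $\delta$.

\paragraph{Legs and children.}
Let $X$ be a block with $|X|\ge2$. A sub-block of $X$ is \emph{big} if its size exceeds $\max\{1,|X|/B\}$. The \emph{legs} of $X$ are its maximal sub-blocks that are not big. The \emph{children} of $X$ are obtained by splitting each leg $Z$ into its $(\diam(Z)/K)$-balls. The children are blocks, and they partition $X$.

\paragraph{Clusters.}
Passing repeatedly to the child that contains $v\in S$ gives a chain $S=X_0(v)\supset X_1(v)\supset\dots\supset\{v\}$. The \emph{profile} of $v$ is the sequence of integers $\lceil\log_B|X_j(v)|\rceil$, which decreases strictly to $0$. A \emph{hierarchy} consists of $S$, $u$, the blocks, and one profile
\[
h_0>h_1>\dots>h_J=0 .
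\]
The vertices with this profile, and the marks at these vertices, are \emph{retained}. The \emph{level-$j$ clusters} are the sets $X_j(v)$ for retained $v$. They are disjoint, and their sizes lie in $(B^{h_j-1},B^{h_j}]$. Hence, for $i\le j$,
\begin{equation}\label{eq:count}
\text{a level-$i$ cluster contains at most $B^{h_i-h_j+1}$ level-$j$ clusters.}
\end{equation}
The \emph{width} of a level $j<J$ is $q_j=h_j-h_{j+1}\ge1$.

\begin{claim}\label{clm:hierarchy}
Let $N$ be sufficiently large, and consider any set of marks on a set of $N$ vertices. Some hierarchy on a subset of these vertices retains at least an $N^{-3\eta}$ fraction of the marks.
\end{claim}
\begin{proof}
Apply Lemma~\ref{lem:ramsey} repeatedly, removing the subset found each time. Each step removes at least an $N^{-\eta}$ fraction of the remaining vertices, so we get a partition into at most $N^\eta\ln N+1$ sets $S$. Within one set, a profile is determined by a subset of $\{1,\dots,h_0-1\}$, so there are at most $2^{\log_BN}\le N^\eta$ profiles. Choose the set and the profile with the most marks.
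\end{proof}

\subsection{Reversals and Ladders}

Fix a hierarchy and a threshold $\Lambda\ge0$. All marks in the rest of this section are retained marks.

\begin{definition}[Reversals and ladders]
Let $x\prec_a x'$ be marks of $a$, and let $y'\prec_b y$ be marks of $b$. The tuple $(x,x',y,y')$ is a \emph{reversal} of $(a,b)$ if its \emph{size} $\sigma=u(x,x')$ satisfies
\[
\sigma>\Lambda\qquad\text{and}\qquad u(x,y),\,u(x',y')\le\sigma/K .
\]
It is \emph{deep} in a cluster $X$ if $x$ and $x'$ lie in different legs of $X$ and $\sigma\le\diam(X)/K$.

A \emph{ladder} of $(a,b)$ is a sequence of \emph{rungs} $(x_s,y_s)$, each consisting of a mark of $a$ and a mark of $b$, such that $(x_s,x_{s'},y_s,y_{s'})$ is a reversal whenever $s<s'$.
\end{definition}

In a reversal we also have $u(y,y')=\sigma$, so $(y',y,x',x)$ is a reversal of $(b,a)$ of the same size. Every subsequence of a ladder is a ladder. Below we write $f=f_{ab}$.

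\begin{claim}\label{clm:jump}
A reversal of size $\sigma$ has $f(x')-f(x)\ge6\sigma/K$. In particular, $a\ne b$.
\end{claim}
\begin{proof}
We have $\phi_a(x')-\phi_a(x)=\dist(x,x')$. By the triangle inequality,
\begin{align*}
\phi_b(x)-\phi_b(x')&\ge\dist(y',y)-\dist(x,y)-\dist(y',x'),\\
\dist(y',y)&\ge\dist(x',x)-\dist(x',y')-\dist(y,x).
\end{align*}
Adding these gives $f(x')-f(x)\ge\rho(x,x')-\rho(x,y)-\rho(x',y')\ge\sigma/D-2\sigma/K=6\sigma/K$.
\end{proof}

\begin{claim}\label{clm:pack}
If the marks $x_s$ of a ladder lie in a set of diameter at most $\Delta$, then they lie in at most $K^2$ different $(\Delta/K)$-balls.
\end{claim}
\begin{proof}
Assume $\Delta>0$, and keep one rung for each ball. By Claim~\ref{clm:jump}, $f(x_s)$ grows by at least $6\Delta/K^2$ from each rung to the next. By Observation~\ref{obs:potential} it grows by at most $\Delta$ in total.
\end{proof}

The next two claims are the two properties of reversals described in the overview.

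\begin{claim}\label{clm:substitute}
Let $(x,x',y,y')$ be a reversal that is deep in $X$. Then all four marks lie in $X$. Moreover, let $\tilde x\prec_{\tilde a}\tilde x'$ be marks of $\tilde a$, and let $\tilde y'\prec_{\tilde b}\tilde y$ be marks of $\tilde b$, lying in the same children of $X$ as $x,x',y',y$, respectively. Then $(\tilde x,\tilde x',\tilde y,\tilde y')$ is a reversal of $(\tilde a,\tilde b)$ that is deep in $X$.
\end{claim}
\begin{proof}
Let $\sigma$ be the size. All four marks are within distance $\sigma<\diam(X)$ of both $x$ and $x'$, so they lie in $X$ by~\eqref{eq:block}. A leg that contains one of the four misses $x$ or $x'$, so its diameter is at most $\sigma$, again by~\eqref{eq:block}. The four children therefore have diameter at most $\sigma/K$. It follows that $u(\tilde x,\tilde x')=\sigma$ and $u(\tilde x,\tilde y),u(\tilde x',\tilde y')\le\sigma/K$. Finally, $\tilde x$ and $\tilde x'$ lie in the same legs as $x$ and $x'$.
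\end{proof}

\begin{claim}\label{clm:far}
Let $(x_s,x'_s,y_s,y'_s)$ be reversals of $(a,b)$ that are deep in distinct clusters of the same level. Then the pairs $(x_s,y_s)$, sorted along $a$, form a ladder.
\end{claim}
\begin{proof}
Consider two of them, with $x_1\prec_a x_2$, and let $\sigma$ be the larger of their sizes. By~\eqref{eq:block} and deepness, $u(x_1,x_2)\ge K\sigma$. Hence $u(y_1,y_2)=u(x_1,x_2)$, and it only remains to show that $y_2\prec_b y_1$.

Since $K>D$, \eqref{eq:between} shows that $x_2$ is not on the subpath from $x_1$ to $x_1'$. Thus $x_1\prec_a x_1'\prec_a x_2\prec_a x_2'$. By Observation~\ref{obs:potential} and Claim~\ref{clm:jump},
\[
f(y_2')-f(y_1)\ \ge\ f(x_2')-f(x_1)-2\sigma/K\ \ge\ 4\sigma/K\ >\ 0 .
\]
As $f$ is nonincreasing along $b$, we get $y_2'\prec_b y_1$. By~\eqref{eq:between}, $y_1$ is not on the subpath from $y_2'$ to $y_2$. So $y_2\prec_b y_1$.
\end{proof}

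\subsection{Construction and Analysis of the Coloring}

Fix a level $i$. The \emph{depth} of a level $j\ge i$ is $t_j=h_i-h_j\ge j-i$. Relative to $i$, a level $j$ with $i\le j<J$ is
\begin{itemize}
\item \emph{initial} if $t_{j+1}\le t^*$,
\item \emph{wide} if it is not initial and $q_j\ge\eta t_{j+1}$, and
\item \emph{narrow} otherwise.
\end{itemize}
Let $\nu_i$ be the number of wide levels. Since $t_{j+1}=t_j+q_j$, a narrow level satisfies
\begin{equation}\label{eq:narrow}
t_j\ge t^*/2\qquad\text{and}\qquad q_j\le2\eta t_j .
\end{equation}
A wide level has width at least $\eta t^*\ge2/\eta$. So if $\nu$ of the levels $i,\dots,j-1$ are wide, then
\begin{equation}\label{eq:wide}
(2B)^{\nu}\le B^{2\nu}\le B^{\eta t_j}.
\end{equation}

\begin{lemma}\label{lem:color}
Let $R$ be a level-$i$ cluster, and let $F$ be a set of marks in $R$. Give each path $a$ a weight $z_a\ge0$, and write $z(A)=\sum_{a\in A}z_a$. One can choose a set $A_X\subseteq\Pi$ for every cluster $X\subseteq R$ on a narrow level so that the following hold.
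\begin{enumerate}
\item If $\diam(X)\le\Lambda$, then $A_X=\emptyset$. For each narrow level $j$, summing over its clusters $X\subseteq R$,
\[
\sum_X z(A_X)^2\le B^{36\eta t_j}\,z(\Pi)^2 .
\]
\item Delete from $F$ every mark $(v,a)$ with $v\in X$ and $a\in A_X$ for some $X$. The surviving marks can be colored with at most $T(2B)^{\nu_i}\le TB^{\eta h_i}$ colors so that every monochromatic ladder has at most $B^{\eta h_i}$ rungs.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $j_0$ be the last level of depth at most $t^*$. The \emph{type} of a path is the set of ordered pairs $(Y,Y')$ of level-$j_0$ clusters in $R$ such that the path has a mark of $F$ in $Y$ before a mark of $F$ in $Y'$. By~\eqref{eq:count} there are at most $T$ types. At the start, each mark of $F$ is colored by the type of its path.

We process the levels $j=i,\dots,J-1$ in order, each time possibly deleting marks or refining colors. A reversal or ladder is \emph{live} if its marks are undeleted marks of $F$ and currently have the same color. We maintain the following invariant.
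\begin{quote}
$(I_j)$\quad After levels $i,\dots,j-1$ are processed, the marks $x_s$ of any live ladder lie in at most $K^{4(j-i)}$ level-$j$ clusters.
\end{quote}
The statement $(I_i)$ is trivial. The statement $(I_J)$ gives the bound on ladders, since level-$J$ clusters are single vertices and $K^{4(J-i)}\le B^{\eta h_i}$. To pass from $(I_j)$ to $(I_{j+1})$, we arrange the following for every level-$j$ cluster $X\subseteq R$.
\begin{quote}
$(*)$\quad If the marks $x_s$ of a live ladder all lie in $X$, then they lie in at most $K^2$ legs of $X$.
\end{quote}
This suffices, because a live ladder was also live earlier, and within one leg its marks $x_s$ lie in at most $K^2$ children by Claim~\ref{clm:pack}.

Note that $(*)$ holds if no live reversal is deep in $X$. Indeed, the $x_s$ lie in at most $K^2$ of the $(\diam(X)/K)$-balls by Claim~\ref{clm:pack}, and two of them in the same ball but in different legs would give a deep reversal.

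\paragraph{Initial levels.}
We do nothing. Suppose a live reversal $(x,x',y,y')$ of $(a,b)$ is deep in $X$. The paths $a$ and $b$ have the same type, so $a$ has marks $\tilde y'\prec_a\tilde y$ in the same level-$j_0$ clusters as $y'$ and $y$. Since $j+1\le j_0$, these marks lie in the same children of $X$ as $y'$ and $y$. Claim~\ref{clm:substitute} gives a reversal of $(a,a)$, contradicting Claim~\ref{clm:jump}.

\paragraph{Narrow levels.}
Fix a current color $c$, and let $\Pi_c$ be the set of paths whose type is the one recorded in $c$. Let $\omega_c(X)$ be the sum of $z_az_b$ over all ordered pairs $(a,b)$ that have a live reversal of color $c$ that is deep in $X$. By Claim~\ref{clm:far} and $(I_j)$, each pair contributes to at most $K^{4(j-i)}\le B^{\eta t_j}$ clusters of level $j$. Therefore
\begin{equation}\label{eq:omega}
\sum_X\omega_c(X)\le B^{\eta t_j}z(\Pi_c)^2 .
\end{equation}

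For each live reversal $(x,x',y,y')$ of color $c$ that is deep in $X$, let $(Y_1,Y_2,Y_3,Y_4)$ be the children that contain its four marks. By~\eqref{eq:count} and~\eqref{eq:narrow}, at most $B^{4(q_j+1)}\le B^{16\eta t_j}$ quadruples arise in this way. For each quadruple, consider only undeleted marks of color $c$. Let $A$ be the set of paths with such a mark in $Y_1$ before one in $Y_2$. Let $A'$ be the set of paths with such a mark in $Y_4$ before one in $Y_3$. By Claim~\ref{clm:substitute}, every pair in $A\times A'$ contributes to $\omega_c(X)$. So the lighter of $A$ and $A'$ has weight at most $\omega_c(X)^{1/2}$.

Let $A_X$ be the union of these lighter sets over all colors and quadruples, and then perform the deletions for level $j$. Every live reversal that was deep in $X$ loses a mark, so $(*)$ holds. If $\diam(X)\le\Lambda$, no reversal is deep in $X$, so $A_X=\emptyset$.

Colors are refined only at wide levels, by a factor of at most $2B$ each. By~\eqref{eq:wide}, each type therefore accounts for at most $B^{\eta t_j}$ current colors, and $\sum_c z(\Pi_c)\le B^{\eta t_j}z(\Pi)$. The triangle inequality in $\ell_2$ and~\eqref{eq:omega} now give
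\[
\Bigl(\sum_X z(A_X)^2\Bigr)^{1/2}\le B^{16\eta t_j}\sum_c\Bigl(\sum_X\omega_c(X)\Bigr)^{1/2}\le B^{18\eta t_j}z(\Pi).
\]

\paragraph{Wide levels.}
The minimal big sub-blocks of $X$ are disjoint, so there are at most $B$ of them. Choose one vertex from each, call these vertices \emph{cores}, and number them from $1$ to at most $B$. The parent $Z^+$ of a leg $Z$ is big, so it contains a core. Assign one such core to $Z$.

Let $x$ be a mark in a leg with core $o$. Its \emph{sign} is positive if some $v\in S$ precedes $x$ on its path and satisfies $u(v,o)\le u(x,o)/K$, and negative otherwise. We append the number of $o$ and the sign to the color of $x$. This multiplies the number of colors by at most $2B$.

To verify $(*)$, take a live ladder with at least two rungs whose marks $x_s$ lie in distinct legs of $X$. By~\eqref{eq:block} the marks $y_s$ also lie in $X$. So all marks of the ladder have the same core $o$ and the same sign. Let $(x,x',y,y')$ be the reversal formed by two rungs, and let $\sigma$ be its size. The parent of the leg of $x$ contains $o$, so~\eqref{eq:block} gives $u(x,o)\le\sigma$. Likewise $u(x',o)\le\sigma$, and hence
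\begin{equation}\label{eq:core}
\sigma=\max\{u(x,o),u(x',o)\}.
\end{equation}

We claim that $u(x,o)>\sigma/K$. Otherwise $u(y,o)\le\sigma/K$ and $u(x',o)=u(y',o)=\sigma$. Then $x$ witnesses that $x'$ is positive, so $y'$ is positive too. This gives a vertex $v\in S$ with $v\prec_b y'\prec_b y$ and $u(v,o)\le\sigma/K$. Thus $u(v,y)\le\sigma/K$, and~\eqref{eq:between} yields $\sigma=u(y',y)\le D\sigma/K$, a contradiction. The same argument for the reversal $(y',y,x',x)$ shows that $u(y',o)>\sigma/K$. Since $u(x',y')\le\sigma/K$, we also get $u(x',o)>\sigma/K$.

Let $\Delta=\max_s u(x_s,o)$. Comparing each rung with one that attains this maximum shows that $u(x_s,o)>\Delta/K$ for all $s$. By~\eqref{eq:core}, all distances between the $x_s$ lie in $(\Delta/K,\Delta]$. Claim~\ref{clm:pack} shows that there are at most $K^2$ rungs, which proves $(*)$.

At the end there are at most $T(2B)^{\nu_i}$ colors. This is at most $TB^{\eta h_i}$ by~\eqref{eq:wide} with $j=J$.
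\end{proof}

\section{An upper bound for arbitrary weights}\label{sec:linear}

We now prove our first theorem, restated here.

\linearthm*

Define the constants $\kappa=T(2B)^{1/\eta^2}$ and $k=\lceil2\kappa/\eta\rceil$. The main step is the following lemma.

\begin{lemma}\label{lem:rich}
There is a constant $N_0$ with the following property. If $N\ge N_0$ vertices each carry at least $k$ marks from a given set of $p$ paths, then $p>N^{1/2-35\eta}$.
\end{lemma}

Suppose instead that $p\le N^{1/2-35\eta}$. Keep exactly $k$ marks of these paths at each of the $N$ vertices, and ignore all other marks. Claim~\ref{clm:hierarchy} gives a hierarchy that retains $M\ge kN^{1-3\eta}$ marks, exactly $k$ at each retained vertex. We have $N^{1-3\eta}\le B^{h_0}\le BN$. So, for large $N$,
\begin{equation}\label{eq:long}
M/p\ \ge\ N^{1/2+32\eta}\ \ge\ B^{(1/2+30\eta)h_0}.
\end{equation}

\subsection{Choosing a Cluster}

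For a retained mark $x=(v,a)$, let $L_j(x)$ be the number of retained marks of $a$ in $X_j(v)$, and set
\[
g_j(x)=\log_BL_j(x)-(1/2+20\eta)h_j .
\]
Note that $g_J(x)=0$. A level $i<J$ is a \emph{peak} for $x$ if $g_i(x)>g_j(x)$ for all $j>i$. Let $\beta_i$ be the fraction of retained marks for which $i$ is a peak. The first half of the next proof is a record-counting argument in the style of Pliss's lemma~\cite{Pli72}.

\begin{claim}\label{clm:peak}
Some level $i$ satisfies $\beta_i\ge2\eta$, $h_i>\eta h_0$, and $\nu_i\le1/\eta^2$.
\end{claim}
\begin{proof}
Let $x$ be a uniformly random retained mark. Each path contributes at most $1$ to $\sum_x1/L_0(x)$, so $\E[1/L_0]\le p/M$. Jensen's inequality and~\eqref{eq:long} give $\E[g_0]\ge10\eta h_0$.

The difference $\max_{j\ge i}g_j-\max_{j\ge i+1}g_j$ is zero unless $i$ is a peak. At a peak it is at most $g_i-g_{i+1}\le\log_B(L_i/L_{i+1})$. Summing over $i$,
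\[
g_0\le\sum_{i\text{ a peak}}\log_B(L_i/L_{i+1}).
\]
Next we bound these terms. Sum $L_i/L_{i+1}$ over the marks of one path in one level-$i$ cluster. The result is $L_i$ times the number of children in which the path has a mark. By~\eqref{eq:count}, the variable $\xi_i=B^{-q_i-1}L_i/L_{i+1}$ therefore has expectation at most $1$. Also,
\[
\log_B(L_i/L_{i+1})=q_i+1+\log_B\xi_i\le2q_i+\eta\xi_i .
\]
Taking expectations and using $J\le h_0$, we obtain $10\eta h_0\le2\sum_iq_i\beta_i+\eta h_0$. Hence $\sum_iq_i\beta_i\ge4\eta h_0$.

The widths sum to $h_0$. So levels with $\beta_i<2\eta$ contribute at most $2\eta h_0$ to $\sum_iq_i\beta_i$, and levels with $h_i\le\eta h_0$ contribute at most $\eta h_0$. The levels that satisfy the first two conditions of the claim thus have total width at least $\eta h_0$.

Finally, level $j$ is wide relative to $i\le j$ only if $q_i+\dots+q_j\le q_j/\eta$. For fixed $j$, the levels $i$ with this property have total width at most $q_j/\eta$. Hence $\sum_iq_i\nu_i\le h_0/\eta$, and one of the levels found above has $\nu_i\le1/\eta^2$.
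\end{proof}

\subsection{Finishing the Proof of Theorem~\ref{thm:linear}}

\begin{proof}[Proof of Lemma~\ref{lem:rich}]
Take $i$ from Claim~\ref{clm:peak}. By averaging, there is a level-$i$ cluster $R$, with $M_R$ retained marks, in which the set $F$ of marks that have a peak at $i$ satisfies $|F|\ge2\eta M_R$. Let $z_a$ be the number of retained marks of $a$ in $R$, so that $z(\Pi)=M_R$. For a mark $x\in F$ of the path $a$ and a level $j>i$, the definition of a peak says that
\begin{equation}\label{eq:spread}
L_j(x)<z_aB^{-(1/2+20\eta)t_j}.
\end{equation}

Apply Lemma~\ref{lem:color} with $\Lambda=0$. It uses at most $\kappa$ colors. By~\eqref{eq:spread}, \eqref{eq:count}, and the Cauchy--Schwarz inequality, the number of marks deleted at a narrow level $j$ is at most
\[
B^{-(1/2+20\eta)t_j}\sum_Xz(A_X)\ \le\ B^{-(1/2+20\eta)t_j}\cdot B^{(t_j+1)/2}\cdot B^{18\eta t_j}M_R\ \le\ B^{1-2\eta t_j}M_R .
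\]
Distinct levels have distinct depths. By~\eqref{eq:narrow} and~\eqref{eq:tail}, at most $\eta M_R$ marks are deleted in total, so at least $\eta M_R$ survive.

A \emph{collision} is a pair of surviving marks with the same vertex and the same color. There are $M_R/k$ retained vertices in $R$, so the number of collisions is at least
\[
\eta M_R-\kappa M_R/k\ \ge\ \eta M_R/2 .
\]

For an upper bound, fix two paths and a color. By Observation~\ref{obs:enter}, the paths visit any two of their collisions in opposite orders. These collisions therefore form a monochromatic ladder, and there are at most $B^{\eta h_i}$ of them. By~\eqref{eq:spread} with $j=J$, a path with a mark in $F$ has $z_a>B^{(1/2+20\eta)h_i}$. So there are at most $M_RB^{-(1/2+20\eta)h_i}$ such paths. Since $M_R\le kB^{h_i}$, the number of collisions is at most
\[
\kappa B^{\eta h_i}\cdot M_R^2B^{-(1+40\eta)h_i}\ \le\ \kappa k\,B^{-39\eta h_i}M_R .
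\]
As $B^{h_i}\ge B^{\eta h_0}\ge N^{\eta(1-3\eta)}$, the two bounds contradict each other for large $N$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:linear}]
Choose $\eta$ with $1/(1/2-35\eta)\le2+\eps$. By Lemma~\ref{lem:rich}, for any set of $p'\ge1$ paths, only $O(p'^{\,2+\eps})$ vertices carry at least $k$ of their marks.

For $1\le g\le p$, let $N_g$ be the number of vertices with at least $gk$ marks. Split $\Pi$ into $g$ groups of at most $2p/g$ paths each. A vertex counted by $N_g$ has at least $k$ marks from one group, so $N_g=O(g\,(p/g)^{2+\eps})$. No vertex has more than $p$ marks. Therefore
\[
|E(H)|\ \le\ k\Bigl(n+\sum_{g=1}^pN_g\Bigr)=O\Bigl(n+p^{2+\eps}\sum_{g\ge1}g^{-1-\eps}\Bigr)=O(n+p^{2+\eps}).\qedhere
\]
\end{proof}

\section{An upper bound for integer weights}\label{sec:tight}

We turn to the second theorem.

\tightthm*

After the preprocessing of Section~\ref{sec:notation}, all roundtrip distances are integers that are at most $U=4n^6W$. Let $\ell=\lceil\log_2n\rceil$. We need the directed low-diameter decomposition of~\cite{BNW22}, in the sharper form of~\cite{BFHL25}. It is also the basic tool of~\cite{AHW25}.

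\begin{lemma}[\cite{BFHL25}]\label{lem:ldd}
There is $\alpha=O(\log n\log\log n)$, with $\alpha\ge1$, such that the following holds for every $n$-vertex directed graph $G$ with positive integer weights $w$ and every $\Delta>0$. There is a random edge set $E'$ with $\Pr[e\in E']\le\alpha w(e)/\Delta$ for every edge $e$, such that $\dist_G(x,y)\le\Delta$ whenever $x$ and $y$ lie in the same strongly connected component of $G-E'$.
\end{lemma}

Apply Claim~\ref{clm:hierarchy} to all marks, with $N=n$. The resulting hierarchy retains at least $n^{-3\eta}|E(H)|$ marks. A \emph{link} is a pair $(x,x')$ of consecutive retained marks on the same path. Its \emph{tail} is $x$, its \emph{head} is $x'$, and its \emph{length} is $\dist(x,x')$. All but at most $p$ retained marks are the head of exactly one link. A link has \emph{scale} $r$, a power of two, if $r\le\rho(x,x')<2r$. There are $O(\log U)$ scales.

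Until the final proof we fix a scale $r$ and consider only links of that scale. Set
\[
\theta=r/(12\alpha),\qquad\Lambda=2KD\ell r,\qquad\Psi(n',p')=n'+(n'p')^{2/3}.
\]
Ladders are defined with this threshold $\Lambda$. We first bound the size of a set of links that has no long ladder.

\begin{lemma}\label{lem:class}
There is $\lambda=O(\ell^2\alpha\log U)$ such that the following holds. Let $F$ be a set of links on at most $n'$ vertices and at most $p'$ paths. Suppose every ladder formed by heads of links in $F$ has at most $\mu$ rungs, where $\mu\ge1$. Then $|F|\le\lambda\mu\,\Psi(n',p')$.
\end{lemma}

\subsection{Ordering the Links}

Two links $(x,x')$ and $(y,y')$ of a path $a$ belong to the same \emph{piece} if $\lfloor\phi_a(x)/\theta\rfloor=\lfloor\phi_a(y)/\theta\rfloor$.

\begin{claim}\label{clm:labels}
There is a set $F'\subseteq F$ with $|F'|\ge|F|/(4\ell)$, and an integer label for each link of $F'$, such that
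\begin{enumerate}
\item links with the same head vertex have equal labels, as do links with the same tail vertex, and
\item labels strictly increase along each piece.
\end{enumerate}
\end{claim}
\begin{proof}
Suppose at least half of the links have length at least $\theta$. These links lie in distinct pieces, so we keep them and give them all the same label.

Otherwise keep only the links of length less than $\theta$. The links kept in one piece span a subpath of length less than $2\theta$. Apply Lemma~\ref{lem:ldd} with $\Delta=r/3$. Each of these subpaths meets $E'$ with probability at most $1/2$. So for some choice of $E'$, at least $|F|/4$ links lie in pieces whose subpaths avoid $E'$. Keep those links.

Number the strongly connected components of $G-E'$ in topological order with $\ell$-bit integers, and give each vertex the number of its component. Numbers do not decrease along the subpath of a kept piece. They increase strictly along a kept link, because its endpoints have roundtrip distance greater than $2\Delta$.

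For each kept link, take the longest common prefix of the numbers of its endpoints. Its length has $\ell$ possible values. Let $F'$ consist of the links with the most frequent length, and label each by its prefix, read as an integer. Either endpoint determines the label, which gives the first property. The bit after the prefix is $0$ at the tail and $1$ at the head. So a later link of the same piece has a larger prefix, which gives the second.
\end{proof}

\subsection{Counting Near-Crossings}\label{sec:crossings}

For a link $e=(x,x')$ and any path $a$, define
\[
\slack_a(e)=\dist(x,x')-\bigl(\phi_a(x')-\phi_a(x)\bigr)\ge0 .
\]
This is zero if $e$ belongs to $a$. For all paths $a,b$ we have
\begin{equation}\label{eq:slack}
f_{ab}(x')-f_{ab}(x)=\slack_b(e)-\slack_a(e).
\end{equation}
Let $e=(x,x')$ and $e'=(y,y')$ be links of $F'$ on paths $a$ and $b$, respectively, and set
\[
\gamma^-=f_{ab}(x)-f_{ab}(y),\qquad\gamma^+=f_{ab}(x')-f_{ab}(y').
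\]
By~\eqref{eq:slack}, $\gamma^+-\gamma^-=\slack_b(e)+\slack_a(e')$.

\begin{definition}[Near-crossing]
The ordered pair $(e,e')$ is a \emph{near-crossing} if the two links have different tail vertices, different head vertices, and equal labels, and
\[
\rho(x',y')\le2\ell r,\qquad\gamma^+>\gamma^-,\qquad|\gamma^+|\le4\ell\,(\gamma^+-\gamma^-).
\]
\end{definition}

Let $\Gamma$ be the undirected bipartite graph with a left and a right copy of each of the at most $n'$ vertices, in which each link of $F'$ joins the left copy of its tail to the right copy of its head. By Observation~\ref{obs:enter}, $\Gamma$ has no parallel edges.

\begin{claim}\label{clm:cycle}
Every cycle of length at most $2\ell$ in $\Gamma$ contains a near-crossing.
\end{claim}
\begin{proof}
The cycle is the union of two matchings $M_1$ and $M_2$ with the same tails and the same heads. Name them so that the total length of the links in $M_1$ is at least that in $M_2$. The terms $\phi_a$ contribute equally to both sums of slacks below, so for every path $a$,
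\[
\sum_{e\in M_2}\slack_a(e)\ \le\ \sum_{e\in M_1}\slack_a(e).
\]
Choose $e,e'\in M_1$ to maximize $\sigma=\slack_a(e')$, where $a$ is the path of $e$. Let $b$ be the path of $e'$. By maximality and the inequality above, each of $\slack_a$ and $\slack_b$ sums to at most $2\ell\sigma$ over the whole cycle.

If $\sigma=0$, then $\slack_a$ vanishes on two links with the same head vertex. This contradicts Observation~\ref{obs:enter}, with $s$ the first vertex of $a$. So $\sigma>0$. In particular $e\ne e'$, and these links have different tails and different heads because $M_1$ is a matching.

We have $\gamma^+-\gamma^-\ge\sigma>0$. Summing~\eqref{eq:slack} along the cycle gives $|\gamma^+|\le4\ell\sigma$. The heads of $e$ and $e'$ are at most $\ell$ links apart on the cycle, so their roundtrip distance is at most $2\ell r$. All labels on the cycle are equal by Claim~\ref{clm:labels}.
\end{proof}

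Let $Q$ be the number of near-crossings. The next claim uses the standard sampling proof of the crossing lemma~\cite{ACNS82,Lei83}.

\begin{claim}\label{clm:many}
If $|F'|\ge8n'$, then $Q\ge|F'|^3/(128\,n'^2)$.
\end{claim}
\begin{proof}
A subgraph of $\Gamma$ with $N$ vertices and more than $2N$ edges contains a subgraph of minimum degree at least $3$. That subgraph has a cycle of length at most $2\ell$, since otherwise a ball of radius $\ell$ in it would contain at least $3\cdot2^\ell-2>2n$ vertices. Applying Claim~\ref{clm:cycle} and deleting one edge at a time, we see that a subgraph with $N$ vertices and $m$ edges contains at least $m-2N$ near-crossings.

Keep each vertex of $\Gamma$ independently with probability $q=8n'/|F'|$. A near-crossing involves four distinct vertices of $\Gamma$. Taking expectations gives $q^4Q\ge q^2|F'|-4qn'=4qn'$, and the claim follows.
\end{proof}

\begin{claim}\label{clm:few}
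For fixed paths $a$ and $b$, there are $O(\mu\,\ell^3\alpha^2\log U)$ near-crossings $(e,e')$ with $e$ on $a$ and $e'$ on $b$.
\end{claim}
\begin{proof}
Order these near-crossings by setting $(e_1,e_1')<(e_2,e_2')$ if $e_1$ strictly precedes $e_2$ on $a$ and $e_1'$ strictly precedes $e_2'$ on $b$. The size of a partial order is at most the size of its largest chain times the size of its largest antichain. We bound the two separately.

\emph{Chains.} If $(e_1,e_1')<(e_2,e_2')$, then $\gamma_1^+\le\gamma_2^-$ by Observation~\ref{obs:potential}. Hence $\gamma_2^+>\gamma_1^+$ and $\gamma_2^+-\gamma_1^+\ge|\gamma_2^+|/(4\ell)$. So at most one member of a chain has $\gamma^+=0$, and for each integer $s\ge0$ only $O(\ell)$ members have $2^s\le|\gamma^+|<2^{s+1}$. Since $\gamma^+$ is an integer and $|\gamma^+|\le U$, a chain has $O(\ell\log U)$ members.

\emph{Antichains.} The two heads of a near-crossing are at $u$-distance at most $2D\ell r=\Lambda/K$, so they lie in a common $\Lambda$-ball. Group the members of an antichain by this ball. Members of different groups use different links on both paths. Being incomparable, they appear in opposite orders on $a$ and $b$. So the heads of one member from each group form a ladder, and there are at most $\mu$ groups.

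Within one group, the values of $\phi_a$ at the heads on $a$ lie in an interval of length $\Lambda$. The values at the corresponding tails lie in an interval of length $\Lambda+2r$. So the group uses $O(\Lambda/\theta)=O(\ell\alpha)$ pieces of $a$, and likewise of $b$.

Finally, suppose two members $(e_1,e_1')$ and $(e_2,e_2')$ use the same piece of $a$ and the same piece of $b$. Each member has a single label, shared by its two links. By Claim~\ref{clm:labels}, the members coincide if their labels are equal, and they are comparable otherwise. So a group has $O(\ell^2\alpha^2)$ members, and an antichain has $O(\mu\ell^2\alpha^2)$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:class}]
By Claims~\ref{clm:many} and~\ref{clm:few}, either $|F'|<8n'$ or $|F'|^3=O(n'^2p'^2\mu\,\ell^3\alpha^2\log U)$. In both cases $|F'|=O(\mu\ell\alpha\log U)\cdot\Psi(n',p')$. The lemma follows from $|F|\le4\ell|F'|$.
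\end{proof}

\subsection{Finishing the Proof of Theorem~\ref{thm:tight}}

\begin{lemma}\label{lem:induction}
Let $R$ be a level-$i$ cluster. Let $F$ be a set of links of scale $r$, on at most $p'$ paths, with both endpoints in $R$. Then
\[
|F|\ \le\ 2T\lambda\,B^{14\eta h_i}\,\Psi(B^{h_i},p').
\]
\end{lemma}
\begin{proof}
We use downward induction on $i$. A level-$J$ cluster is a single vertex and contains no link. For $i<J$, apply Lemma~\ref{lem:color} to the heads of the links in $F$. Let $z_a=1$ if $a$ has a link in $F$, and $z_a=0$ otherwise. A link is deleted or colored according to its head.

Apply Lemma~\ref{lem:class} to each of the at most $TB^{\eta h_i}$ color classes, with $n'=B^{h_i}$ and $\mu=B^{\eta h_i}$. This shows that at most $T\lambda B^{2\eta h_i}\Psi(B^{h_i},p')$ links survive, which is at most half of the claimed bound.

Now consider a link that is deleted because of a cluster $X$ on a narrow level $j$. Then $j>i$ by~\eqref{eq:narrow}. Since $A_X\ne\emptyset$, we have $\diam(X)>\Lambda\ge2Dr$. The endpoints of the link are at $u$-distance less than $2Dr$, so by~\eqref{eq:block} its tail also lies in $X$. The links deleted because of $X$ lie on at most $z(A_X)$ paths. By induction there are at most $2T\lambda B^{14\eta h_j}\Psi(B^{h_j},z(A_X))$ of them.

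Level $j$ has at most $B^{t_j+1}$ clusters in $R$. H\"older's inequality and Lemma~\ref{lem:color} give
\begin{align*}
\sum_X\Psi\bigl(B^{h_j},z(A_X)\bigr)
&\le B^{h_j+t_j+1}+B^{\frac23(h_j+t_j+1)}\Bigl(\sum_Xz(A_X)^2\Bigr)^{1/3}\\
&\le B^{1+12\eta t_j}\,\Psi(B^{h_i},p').
\end{align*}
Since $h_j=h_i-t_j$, the deletions at level $j$ amount to at most $B^{1-2\eta t_j}$ times the claimed bound. By~\eqref{eq:narrow} and~\eqref{eq:tail}, these factors sum to at most $\eta\le1/2$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:tight}]
Apply Lemma~\ref{lem:induction} with $R=S$ for each of the $O(\log U)$ scales. We have $B^{h_0}\le Bn$ and $\log U=O(\log n+\log(2W))$. Also $p\le(np)^{2/3}$, because $p\le n^2$. Therefore
\[
|E(H)|\ \le\ n^{3\eta}\Bigl(p+O\bigl(\lambda\log U\cdot n^{14\eta}\,\Psi(n,p)\bigr)\Bigr)=O\bigl(n^{18\eta}\,\Psi(n,p)\log^2(2W)\bigr).
\]
Choose $\eta\le\eps/54$. If $p\ge n^{1/2-\eps}$, then $\Psi(n,p)\le2n^{2\eps/3}(np)^{2/3}$, and the theorem follows. If $p<n^{1/2-\eps}$, then $p^{2+\eps}\le n$, and Theorem~\ref{thm:linear} gives $O(n)$ edges.
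\end{proof}

\section{Open Problems}

Theorem~\ref{thm:linear} determines the exponent of the threshold but not its lower-order behavior. The constant in our proof grows very quickly as $\eps\to0$, and at $p=n^{1/2}$ we obtain only $n^{1+o(1)}$ edges. It would be interesting to know the right dependence on $\eps$.

Theorem~\ref{thm:tight} is tight up to $n^{o(1)}$ factors as long as $W\le2^{n^{o(1)}}$. We do not know whether the same bound holds in directed graphs with arbitrary weights. Lemma~\ref{lem:color} does not depend on $W$, and the weights enter only through the number of scales and the bound on chains in Claim~\ref{clm:few}.

\end{document}
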